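\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\nb}{nb}
\DeclareMathOperator{\simp}{s}

\begin{document}

\title[Neighborly polytopes of odd dimension]{The Number of Neighborly Polytopes\\ of Odd Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

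\keywords{Neighborly polytopes, enumeration, hyperplane arrangements, cuttings}

\begin{abstract}
We determine the leading term in the exponent of the number of neighborly polytopes of odd dimension. For fixed odd $d\geq 7$, the number of labeled simplicial neighborly $d$-polytopes with $n$ vertices lies between $(n!)^{(d-1)(d-3)/2-o(1)}$ and $(n!)^{d(d-1)/2+o(1)}$. The previous lower bound, due to Padrol, has exponent $(d-1)/2$. Our polytopes are small perturbations of one neighborly polytope with many non-simplicial facets, and we count them as chambers of a hyperplane arrangement. To show that the coefficient $1/2$ of $d^2$ is optimal, we certify the facets of a polytope from a sample of its vertices.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Enumerating the combinatorial types of convex polytopes is an old problem, in which combinatorics meets real algebraic geometry. The known upper bounds come from sign patterns of polynomials, while the lower bounds come from explicit constructions. Neighborly polytopes have supplied many of these constructions. In this paper we count the \emph{neighborly polytopes of odd dimension}.

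Let us fix the terms. A $d$-polytope is \emph{neighborly} if any $\lfloor d/2\rfloor$ of its vertices form the vertex set of a face. We label the vertices by a fixed set of size $n$, and we identify two polytopes when they have the same labeled faces. Write $\simp_d(n)$ for the number of simplicial $d$-polytopes with $n$ labeled vertices, and $\nb_d(n)$ for the number of those that are neighborly. The dimension is fixed and $n$ tends to infinity. Forgetting the labels divides these numbers by at most $n!$.

Goodman and Pollack \cite{GP} and Alon \cite{Alon} proved the upper bound $(n!)^{O(d^2)}$, Alon with the exponent $d^2+o(1)$. Shemer \cite{Shemer} constructed superexponentially many neighborly polytopes by sewing. Padrol \cite{Padrol} improved this to
\[
\nb_d(n)\ \geq\ (n!)^{\lfloor d/2\rfloor-o(1)},
\]
which to our knowledge is the best published bound. For a decade it was also the best lower bound for all polytopes, until Padrol, Philippe and Santos \cite{PPS} reached the exponent $d-2$ without requiring neighborliness. These works leave the following question open.

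\begin{problem}
Find the growth of $\log \nb_d(n)/\log n!$ as a function of $d$, and compare it with that of $\log \simp_d(n)/\log n!$.
\end{problem}

We answer it to leading order for odd $d$. Our main results say that
\[
\nb_d(n)=(n!)^{d^2/2+O(d)}
\]
(Theorems~\ref{thm:lower} and~\ref{thm:upper}), and that $\log\nb_d(n)\geq(1-3/d-o(1))\log \simp_d(n)$ for odd $d\geq7$ (Corollary~\ref{cor:main}). We do not determine the term of order $d$ in the exponent. Our construction does not produce neighborly polytopes of even dimension, for a reason given in Remark~\ref{rem:even}.

The paper has three more sections. In Section~\ref{sec:curve} we place $n$ points in arithmetic progression on a curve in $\RR^{2k+1}$. Their convex hull is neighborly and has of the order of $n^k$ non-simplicial facets. Progressions on curves are the classical source of coplanarities in the orchard problem and its higher-dimensional versions \cite{LS}. Complexes with many non-simplicial cells, each of which can be triangulated in two ways, were used to count spheres by Pfeifle and Ziegler \cite{PZ} and by Nevo, Santos and Wilson \cite{NSW}. For polytopes these choices cannot be made independently. In Section~\ref{sec:perturb} we show that a perturbation of the vertices makes them according to the signs of explicit linear forms.

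In Section~\ref{sec:count} we count the chambers of the resulting arrangement. We add one point at a time, as in the lower bounds for order types in \cite{Alon,GP}. We then prove the upper bound. It combines the sign pattern method of those papers with random sampling as in Clarkson and Shor \cite{CS} and with the reweighting technique of Chazelle and Welzl \cite{CW}.

\section{Geometry of the curve}\label{sec:curve}

Fix $k\geq2$ and $d=2k+1$. We work with the curve
\[
\gamma\colon\RR\to\RR^{d},\qquad \gamma(t)=(t,t^2,\dots,t^{2k},t^{2k+2}).
\]
Composition with $\gamma$ identifies the affine functions on $\RR^d$ with the space
\[
V=\{p\in\RR[t] : \deg p\leq 2k+2,\ \text{the coefficient of $t^{2k+1}$ in $p$ is zero}\}.
\]
We use the same letter for an element of $V$ and for its affine function. We write $p^\flat$ for the linear part of this function, so that $p(\gamma(t)+v)=p(t)+p^\flat(v)$.

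Let $n>d+1$ and $N=\lfloor n/2\rfloor$. Our set of labels is
\[
T=\{\pm\tfrac12,\pm\tfrac32,\dots,\pm(N-\tfrac12)\},
\]
together with $N+\frac12$ if $n$ is odd. The polytope $\conv\gamma(T)$ is neighborly. Indeed, if $S\subset T$ has $k$ elements, then $\prod_{s\in S}(t-s)^2$ belongs to $V$, vanishes on $S$ and is positive on $T\smallsetminus S$. The missing monomial $t^{2k+1}$ gives this polytope many non-simplicial facets, which we now describe.

\begin{definition}
A tuple $a=(a_0,\dots,a_k)$ of integers is \emph{balanced} if $|a_i|\leq N-1$ for all $i$, $|a_i-a_j|\geq2$ for $i\neq j$, and $a_0+\dots+a_k=0$. For such a tuple we set
\[
C_a^{\pm}=\{a_0\pm\tfrac12,\dots,a_k\pm\tfrac12\},\qquad C_a=C_a^+\cup C_a^-,\qquad
f_a(t)=\prod_{i=0}^k\bigl((t-a_i)^2-\tfrac14\bigr).
\]
\end{definition}

\begin{proposition}\label{pr:circuit}
Let $a$ be balanced. Then $f_a$ belongs to $V$, vanishes on the $d+1$ points of $C_a$, and is positive on $T\smallsetminus C_a$. The numbers $\lambda_t=1/f_a'(t)$, for $t\in C_a$, are positive on $C_a^+$ and negative on $C_a^-$, and they satisfy
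\begin{equation}\label{eq:dependence}
\sum_{t\in C_a}\lambda_t\,p(t)=0\qquad\text{for all }p\in V.
\end{equation}
\end{proposition}

\begin{proof}
The coefficient of $t^{2k+1}$ in $f_a$ is $-2\sum a_i=0$. The roots of $f_a$ are simple, and $f_a$ is negative exactly on the intervals $(a_i-\frac12,a_i+\frac12)$, which contain no point of $T$. This gives the assertions about signs.

Every $p\in V$ is a multiple of $f_a$ plus a polynomial $q$ of degree at most $2k$. By Lagrange interpolation at the $2k+2$ points of $C_a$, the sum $\sum\lambda_tq(t)$ is the coefficient of $t^{2k+1}$ in $q$, which is zero.
\end{proof}

\begin{example}
Take $k=2$ and $a=(-2,0,2)$. Then $C_a=\{\pm\frac12,\pm\frac32,\pm\frac52\}$ and
\[
f_a=t^6-\tfrac{35}{4}t^4+\tfrac{259}{16}t^2-\tfrac{225}{64}.
\]
Listed by increasing $t$, the $\lambda_t$ are a positive multiple of $(-1,5,-10,10,-5,1)$. The six points span a $4$-dimensional facet, in whose interior the triangles on $C_a^+=\{-\frac32,\frac12,\frac52\}$ and $C_a^-=\{-\frac52,-\frac12,\frac32\}$ cross. Neither triangle is a face, but this does not affect the edges of the polytope. \qed
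\end{example}

We also need to know how many directions the normals of these facets span when one entry of $a$ is fixed. Put
\[
\rho=2k\quad\text{if }k\geq3,\qquad\qquad \rho=3\quad\text{if }k=2.
\]

\begin{lemma}\label{lm:span}
For every real $\sigma$, the polynomials $g=\prod_{i=1}^k((t-a_i)^2-\frac14)$ with $a_1,\dots,a_k\in\RR$ and $a_1+\dots+a_k=\sigma$ span a space of dimension $\rho$.
\end{lemma}

\begin{proof}
After translating $t$ we may assume $\sigma=0$. Let $c_j$ be the coefficient of $t^{2k-j}$ in $g$, viewed as a polynomial function on the hyperplane $\sum a_i=0$. The dimension we want is that of the span of $c_0,\dots,c_{2k}$.

Write $\prod_i(t-a_i)=\sum_u e_ut^{k-u}$. On the hyperplane we have $e_0=1$ and $e_1=0$, while $e_2,\dots,e_k$ are algebraically independent. The function $c_j$ has degree at most $j$, and its part of degree $j$ is $\sum_{u+w=j}e_ue_w$. This part is nonzero exactly when $j$ is a sum of two elements of $\{0,2,3,\dots,k\}$.

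For $k\geq3$ this holds for all $j\neq1$ with $0\le j\le 2k$. The corresponding $2k$ functions $c_j$ have distinct degrees, so they are independent, and $c_1=0$. For $k=2$ it holds for $j=0,2,4$, and $c_1=c_3=0$ because $g$ is even.
\end{proof}

\section{Perturbing the polytope}\label{sec:perturb}

Let $v=(v_t)_{t\in T}$ be a family of vectors in $\RR^d$. We call $v$ \emph{generic} if its $dn$ coordinates are algebraically independent over $\QQ$. For $\eps>0$ set
\[
x_t(\eps)=\gamma(t)+\eps v_t,\qquad P(v,\eps)=\conv\{x_t(\eps):t\in T\}.
\]

\begin{lemma}\label{lm:neighborly}
If $v$ is generic and $\eps$ is small enough, then $P(v,\eps)$ is a simplicial neighborly $d$-polytope with $n$ vertices.
\end{lemma}

\begin{proof}
The affine determinant of any $d+1$ of the points $x_t(\eps)$ is a polynomial in $\eps$. Its coefficient of $\eps^d$ is the affine determinant of the corresponding $v_t$, which is nonzero. Hence the points are in general position for small $\eps>0$.

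Let $S\subset T$ have $k$ elements, and let $p=\prod_{s\in S}(t-s)^2$. Evaluation at the points $x_s(\eps)$, $s\in S$, is an isomorphism on the polynomials of degree less than $k$ when $\eps=0$, hence also for small $\eps$. We can therefore change $p$ by $O(\eps)$ so that it vanishes at these points. It remains positive at all the others. Thus $S$ spans a face, which is a simplex, and every point is a vertex.
\end{proof}

The perturbation breaks the facet $C_a$ into simplices. The following linear form in $v$ records how it does so:
\begin{equation}\label{eq:wall}
L_a(v)=\sum_{t\in C_a}\frac{f_a^\flat(v_t)}{f_a'(t)}.
\end{equation}
It has rational coefficients. Since $f_a^\flat\neq0$, it involves $v_t$ for every $t\in C_a$. In particular it does not vanish at a generic $v$.

\begin{theorem}\label{thm:walls}
Let $v$ be generic and let $a$ be balanced. For all sufficiently small $\eps>0$, the set $C_a^+$ is the vertex set of a face of $P(v,\eps)$ if and only if $L_a(v)<0$.
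\end{theorem}

\begin{proof}
By \eqref{eq:dependence}, every $p\in V$ satisfies
\begin{equation}\label{eq:pairing}
\sum_{t\in C_a}\lambda_t\,p(x_t(\eps))=\eps\sum_{t\in C_a}\lambda_t\,p^\flat(v_t).
\end{equation}

Suppose first that $L_a(v)<0$. We look for a polynomial $q$ of degree at most $2k$ and a number $\mu$ such that $f_a+q$ takes the value $0$ at $x_t(\eps)$ for $t\in C_a^+$, and the value $\mu$ for $t\in C_a^-$. This is a square linear system in $(q,\mu)$. At $\eps=0$ it is homogeneous and has only the zero solution: \eqref{eq:dependence} forces $\mu=0$, and then $q$ has $2k+2$ roots. So for small $\eps$ there is a solution, and it is $O(\eps)$. Applying \eqref{eq:pairing} to $f_a+q$ gives
\[
\mu\sum_{t\in C_a^-}\lambda_t=\eps L_a(v)+O(\eps^2).
\]
The sum on the left is negative, so $\mu>0$. The function $f_a+q$ is also positive at the points labeled by $T\smallsetminus C_a$, because $f_a$ is positive there when $\eps=0$. Hence $C_a^+$ spans a face.

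Conversely, suppose that $C_a^+$ spans a face along a sequence $\eps\to0$. Choose $p_\eps\in V$ of norm one, vanishing on this face and positive at all other vertices. Along a subsequence, $p_\eps$ converges to some $p\neq0$ which is nonnegative on $T$ and vanishes on $C_a^+$. By \eqref{eq:dependence} it also vanishes on $C_a^-$. Thus $p$ is a multiple of $f_a$, and the multiple is positive since $T\neq C_a$. The left side of \eqref{eq:pairing} is negative for $p_\eps$. Dividing by $\eps$ and passing to the limit gives $L_a(v)\leq0$, so $L_a(v)<0$.
\end{proof}

There are finitely many balanced tuples, and every chamber of the arrangement $\{L_a=0\}$ contains a generic point. We obtain the following reduction.

\begin{corollary}\label{cor:chambers}
The number $\nb_d(n)$ is at least the number of chambers of the arrangement of hyperplanes $\{L_a=0\}$ in $(\RR^d)^T$, where $a$ runs over the balanced tuples.
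\end{corollary}

\begin{remark}\label{rem:even}
The parity of $d$ is essential. A circuit on $d+1=2k+2$ points can have $k+1$ points on each side, so the two triangulations of a facet $C_a$ have the same faces with at most $k$ vertices. When $d$ is even, a circuit on at most $d+1$ points has a side with at most $d/2$ points. No facet of a neighborly polytope can then contain a circuit, and small perturbations do not change the polytope.
\end{remark}

\section{The number of neighborly polytopes}\label{sec:count}

\subsection{Lower and upper bounds}

We state the two bounds here and prove them in the remaining subsections. From now on all constants, including the implied ones, depend only on the dimension.

\begin{theorem}\label{thm:lower}
For every odd $d\geq7$ there is a constant $c>0$ such that, for large $n$,
\[
\nb_d(n)\ \geq\ c^n\,(n!)^{(d-1)(d-3)/2}.
\]
For $d=5$ the same holds with exponent $3$.
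\end{theorem}

\begin{theorem}\label{thm:upper}
For every odd $d\geq5$,
\[
\nb_d(n)\ \leq\ \simp_d(n)\ \leq\ (n!)^{d(d-1)/2}(\log n)^{O(n)}.
\]
\end{theorem}

The table compares these exponents with those of \cite{Padrol} and \cite{Alon}.

\smallskip
\begin{center}
\begin{tabular}{lccccc}
\hline\hline
$d$ & 5 & 7 & 9 & 11 & 13\\
\hline
previous lower bound & 2 & 3 & 4 & 5 & 6\\
Theorem~\ref{thm:lower} & 3 & 12 & 24 & 40 & 60\\
Theorem~\ref{thm:upper} & 10 & 21 & 36 & 55 & 78\\
previous upper bound & 25 & 49 & 81 & 121 & 169\\
\hline\hline
\end{tabular}
\end{center}
\smallskip

Both $c^n$ and $(\log n)^{O(n)}$ are $(n!)^{o(1)}$, so the two theorems combine as follows.

\begin{corollary}\label{cor:main}
For odd $d\geq7$, the number of simplicial neighborly $d$-polytopes with $n$ vertices, labeled or not, is $(n!)^{d^2/2+O(d)}$. Moreover,
\[
\liminf_{n\to\infty}\frac{\log\nb_d(n)}{\log\simp_d(n)}\ \geq\ 1-\frac3d.
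\]
\end{corollary}

\subsection{Counting chambers}

We choose the vectors $v_t$ one at a time, in order of increasing $|t|$, with ties broken arbitrarily. To a label $s$ we attach a family of forms $L_a$ that involve $v_s$ and otherwise only earlier vectors.

Fix real numbers $-1<\alpha_1<\dots<\alpha_k<1$ with sum $-1$, and a small constant $\eta>0$. For $s=m+\frac12$ with $m\leq N-1$, let $\cA_s$ consist of the integer tuples $a$ with
\[
a_0=m,\qquad |a_i-\alpha_im|\leq\eta m\quad(1\leq i\leq k-1),\qquad a_k=-m-a_1-\dots-a_{k-1}.
\]
If $\eta$ is small enough and $m$ exceeds a constant $m_0$, then $a_1<\dots<a_k$ differ by at least $2$ and satisfy $|a_i|\leq m-2$. These tuples are then balanced, their sets $C_a$ are distinct, and every element of $C_a\smallsetminus\{s\}$ has absolute value less than $|s|$. Set $\cA_{-s}=\{-a:a\in\cA_s\}$.

\begin{proposition}\label{pr:step}
There are constants $c_1>0$ and $m_0$ with the following property. Let $|s|=m+\frac12$ with $m_0\leq m\leq N-1$, and fix the vectors $v_t$ with $|t|<|s|$ so that their coordinates are algebraically independent over $\QQ$. Then the equations $L_a=0$, for $a\in\cA_s$, divide the space of vectors $v_s$ into at least $c_1m^{\rho(k-1)}$ chambers.
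\end{proposition}

\begin{proof}
We treat $s>0$, the other case being symmetric. Let $W\subset V$ be the span of the polynomials $((t-m)^2-\frac14)\,g$, where $g$ is as in Lemma~\ref{lm:span} with $\sigma=-m$. It has dimension $\rho$ and contains $f_a$ for all $a\in\cA_s$. Its elements vanish at $s$, so it contains no nonzero constant. Hence the map that sends $v_s$ to the functional $\varphi\colon f\mapsto f^\flat(v_s)$ is onto the dual space $W^*$. By \eqref{eq:wall}, it suffices to count the chambers in $W^*$ of the affine hyperplanes
\begin{equation}\label{eq:affinewall}
H_a:\quad\varphi(f_a)=-f_a'(s)\sum_{t\in C_a\smallsetminus\{s\}}\frac{f_a^\flat(v_t)}{f_a'(t)},\qquad a\in\cA_s.
\end{equation}

First, we show that there are many bases among the normals $f_a$. The determinant of $\rho$ of them, in a fixed basis of $W$, is a polynomial of degree at most $2k\rho$ in their $\rho(k-1)$ free parameters. It is nonzero by the definition of $W$. Each parameter ranges over at least $\eta m$ integers. By the Schwartz--Zippel lemma \cite{Schwartz}, the determinant is nonzero on at least half of this grid once $m$ is large. So at least $(\eta m)^{\rho(k-1)}/(2\,\rho!)$ subsets $I\subset\cA_s$ index a basis of $W$. Each such $I$ defines a vertex $\varphi_I=\bigcap_{a\in I}H_a$.

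Second, we show that few of these vertices coincide. Put $U=\bigcup_{a\in I}C_a$. For $b\in\cA_s$, the number $\varphi_I(f_b)$ is a rational linear combination of the coordinates of the $v_t$ with $t\in U\smallsetminus\{s\}$. If $C_b\not\subset U$, then the right side of \eqref{eq:affinewall} for $b$ involves some $v_t$ with $t\notin U$. Algebraic independence gives $\varphi_I\notin H_b$. Since $|U|\leq\rho(d+1)$, only a bounded number of the hyperplanes pass through $\varphi_I$. Thus each vertex comes from a bounded number of sets $I$.

Finally, an arrangement has at least as many chambers as vertices. To see this, take a generic linear function $\xi$ on $W^*$. The $\rho$ hyperplanes that define $\varphi_I$ bound a simplicial cone on which $\xi$ has its unique minimum at $\varphi_I$. Some chamber lies in this cone and has $\varphi_I$ in its closure, and this chamber determines $\varphi_I$.
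\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
At each label $s$ covered by Proposition~\ref{pr:step}, choose one of the chambers. In it choose $v_s$ with coordinates algebraically independent of all earlier ones. At the other labels choose any $v_s$ with this independence property. Later choices do not change the signs of the $L_a$ with $a\in\cA_s$, so different sequences of chambers give different sign vectors. By Corollary~\ref{cor:chambers},
\[
\nb_d(n)\ \geq\ \prod_{m=m_0}^{N-1}\bigl(c_1m^{\rho(k-1)}\bigr)^2\ \geq\ c^n\,(n!)^{\rho(k-1)},
\]
where we used $n!\leq2^{O(n)}((N-1)!)^2$. The exponent $\rho(k-1)$ equals $(d-1)(d-3)/2$ for $k\geq3$, and $3$ for $k=2$.
\end{proof}

\subsection{Sampling the vertices}

We turn to the upper bound. It uses three standard results.

\begin{enumerate}
\item[(U)] A $d$-polytope with at most $n$ vertices has $O(n^{\lfloor d/2\rfloor})$ facets \cite{McMullen}.
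\item[(S)] If $K\geq M$, then $K$ real polynomials of degree at most $D$ in $M$ variables attain at most $(50DK/M)^M$ sign vectors in $\{-,0,+\}^K$. See \cite{Warren,PR} and \cite[Section~6.2]{MatBook}.
\item[(C)] Consider finitely many hyperplanes in $\RR^d$ with positive weights of total $\Omega$, and let $r\geq1$. Then $\RR^d$ is covered by $O(r^d)$ closed, possibly unbounded, simplices such that the hyperplanes meeting the interior of any one of them have total weight at most $\Omega/r$ \cite{CF,MatPartition}.
\end{enumerate}

Realize each simplicial polytope $P$ by points $x_1,\dots,x_n$ in general position. For a $d$-subset $S$ of the labels, let $g_S(x)$ be the affine determinant of the points of $S$ and $x$. It is an affine function of $x$, whose coefficients are polynomials of degree at most $d$ in the $x_i$. We attach to $P$ a \emph{code} in three parts.

\smallskip
\emph{The sample.} Select each label independently with probability $1/\log n$. Consider an open half-space whose boundary is spanned by $d$ of the points and which contains more than $(d+2)\log^2n$ points. It contains no selected point with probability at most $n^{-d-2}$, and there are at most $2n^d$ such half-spaces. Hence for large $n$ there is a set $R$ of labels with $d+1\leq|R|\leq2n/\log n$, such that each facet of $Q=\conv\{x_i:i\in R\}$ has $O(\log^2n)$ points beyond it. We record $R$. There are at most $2^n$ possibilities.

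\smallskip
\emph{The type of the sample.} We record the signs of the affine determinants of all $(d+1)$-subsets of $R$. We also record the signs of the determinants of the coefficient vectors of any $d+1$ functions among the constant $1$ and the $g_S$ with $S\subset R$. These are $n^{O(1)}$ polynomials of bounded degree in $d|R|$ variables. By (S) there are $n^{O(|R|)}=2^{O(n)}$ possibilities.

The type determines the set $\cF$ of facets of $Q$. For $\sigma\in\cF$ it also determines the sign for which $h_\sigma=\pm g_\sigma$ is nonnegative on $Q$. A chirotope determines the topes of its oriented matroid \cite[Chapter~3]{OM}, so the type determines the set system
\[
\cS=\bigl\{\{\sigma\in\cF:h_\sigma(x)<0\}\ :\ x\in\RR^d,\ h_\sigma(x)\neq0\text{ for all }\sigma\in\cF\bigr\}.
\]
For $i\notin R$, let $S_i\in\cS$ be the set defined by $x=x_i$.

\smallskip
\emph{The approximate positions.} Let $\omega$ be a positive weight function on $\cF$. We claim that there is a list of $O(n^d)$ pairs $A\subset B$ of subsets of $\cF$, with
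\[
\omega(B\smallsetminus A)\leq\omega(\cF)/n,
\]
such that every $S\in\cS$ satisfies $A\subset S\subset B$ for some pair in the list. Apply (C) with $r=n$. For each simplex, let $A$ consist of the $\sigma$ for which $h_\sigma$ is negative throughout its interior. Obtain $B$ by adding the $\sigma$ whose hyperplanes meet its interior. Every chamber meets the interior of some simplex, and the claim follows. The claim refers only to $\cS$ and $\omega$, so we may fix one such list for each pair $(\cS,\omega)$, independently of the realization.

Start with $\omega\equiv1$ and go through the labels $i\notin R$ in increasing order. For each $i$, record a pair $(A_i,B_i)$ from the current list with $A_i\subset S_i\subset B_i$, and then double the weights on $B_i\smallsetminus A_i$. The current list is determined by what has already been recorded. So this part of the code has at most $2^{O(n)}n^{dn}$ possibilities.

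\smallskip
For $\sigma\in\cF$, let $K(\sigma)$ consist of the $d$ vertices of $\sigma$ and of all $i\notin R$ with $\sigma\in B_i$. This set depends only on the code.

\begin{lemma}\label{lm:lists}
For every $\sigma\in\cF$ we have $|K(\sigma)|=O(\log^2n)$, and $h_\sigma(x_i)>0$ for all $i\notin K(\sigma)$.
\end{lemma}

\begin{proof}
The second assertion follows from $S_i\subset B_i$ and general position. For the first, note that $\sigma\in A_i$ implies that $x_i$ is beyond $\sigma$. This happens for $O(\log^2n)$ labels $i$, by the choice of $R$.

Each step multiplies the total weight by at most $1+1/n$, so the final total is at most $e|\cF|$. If $\sigma\in B_i\smallsetminus A_i$ for exactly $j$ labels $i$, then $\sigma$ has final weight $2^j$. Therefore $j\leq\log_2(e|\cF|)=O(\log n)$.
\end{proof}

\subsection{Certifying facets}

Once the code is known, few signs are needed to recover $P$. The affine functions that are nonnegative on $Q$ form a cone with extreme rays $h_\sigma$. It is a cone over the simple $d$-polytope dual to $Q$. Take the pulling triangulation of this polytope for the lexicographic order on $\cF$. The triangulation depends only on the face lattice of $Q$, hence only on the code. Its number of maximal simplices is at most the number of complete flags, which is $d!\,|\cF|=O(n^k)$ by (U).

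Regard a maximal simplex $\Delta$ as a set of $d+1$ elements of $\cF$, and put $K(\Delta)=\bigcup_{\sigma\in\Delta}K(\sigma)$.

\begin{lemma}\label{lm:certificate}
A $d$-set $S$ spans a facet of $P$ if and only if there are a maximal simplex $\Delta$ with $S\subset K(\Delta)$ and a function $h\in\{g_S,-g_S\}$ such that:
\begin{enumerate}
\item $h$ is a nonnegative combination of the $h_\sigma$ with $\sigma\in\Delta$;
\item $h(x_i)>0$ for all $i\in K(\Delta)\smallsetminus S$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lm:lists}, a nonzero function that satisfies (1) is positive at every $x_i$ with $i\notin K(\Delta)$. So (1) and (2) imply that $S$ spans a facet.

Conversely, let $S$ span a facet, and choose $h=\pm g_S$ nonnegative on $P$. Then (2) holds for any $\Delta$. Since $Q\subset P$, condition (1) holds for some $\Delta$. As $h$ vanishes on the points of $S$, the first observation gives $S\subset K(\Delta)$.
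\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
There are at most $2^{O(n)}n^{dn}$ codes. Fix one of them. It leaves $n^k(\log n)^{O(1)}$ pairs $(\Delta,S)$ to be tested in Lemma~\ref{lm:certificate}.

For each pair, Cramer's rule decides condition (1) from the signs of $d+2$ determinants. Condition (2) asks for $O(\log^2n)$ further signs. All of these are signs of polynomials of degree at most $d(d+1)$ in the $dn$ coordinates of the points, and the polynomials depend only on the code. Their signs determine the facets of $P$. By (S), the number of polytopes with the given code is at most
\[
\bigl(n^{k-1}(\log n)^{O(1)}\bigr)^{dn}.
\]
Multiplying by the number of codes gives $\simp_d(n)\leq n^{dkn}(\log n)^{O(n)}$. The theorem follows, since $n^n\leq e^nn!$ and $dk=d(d-1)/2$.
\end{proof}

\end{document}
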